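\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\poly}{poly}
\newcommand{\SA}{\mathsf{SYM}\circ\mathsf{AND}}
\newcommand{\NEXP}{\mathsf{NEXP}}
\newcommand{\ENP}{\mathsf{E}^{\mathsf{NP}}}
\newcommand{\NTIME}{\mathsf{NTIME}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cU}{\mathcal{U}}

\title{Hypercliques of High Arity, Max-SAT, and Lower Bounds for $\SA$ Circuits via Low-Degree Holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Counting $k$-cliques in an $h$-uniform hypergraph is the bottleneck of many covering and constraint problems, among them Maximum $k$-Coverage. It was recently shown to be solvable in time $O(n^{(1-\eps_h)k})$, with savings $\eps_h$ that are doubly exponentially small in $h$. We ask: (1)~Must the savings vanish this quickly? (2)~Can they be made large enough to pass the $\log n$ barrier in circuit and communication complexity?

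(1) We give a deterministic algorithm with savings $\eps_h=h^{-O(\log h)}$. It yields an algorithm for Max-SAT that runs in time $2^{n-n^{1-o(1)}}$, even with quasi-polynomially many clauses of unbounded width. (2)~We deduce that $\NEXP$ has no $\SA$ circuits of quasi-polynomial size. We also obtain a function in $\ENP$ whose deterministic number-on-forehead complexity is $n^{1-o(1)}$ for any polylogarithmic number of players.

The algorithm is elementary and does not use fast matrix multiplication. Its main ingredient, which we call \emph{low-degree holes}, lets us merge two constraints without enlarging the search space.
\end{abstract}

\section{Introduction}

Suppose that we may pick $k$ out of $n$ given sets and want their union to be as large as possible. This is \emph{Maximum $k$-Coverage}, or \emph{Max $k$-Cover}. If no element is covered more than twice, inclusion-exclusion stops after pairs. We then face a weighted clique problem, on which fast matrix multiplication beats exhaustive search. If elements may be covered $h$ times, the objective has terms of \emph{arity} $h$. We then face the \emph{$h$-uniform $k$-hyperclique} problem: find $k$ vertices of a hypergraph such that any $h$ of them form an edge.

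Fischer, K\"unnemann and Red\v{z}i\'c~\cite{FKR26} built a complete picture of Max $k$-Cover on this distinction. Their arity-reducing hypercuts avoid interactions of arity three where possible, and the remaining ones are enumerated. They proved the resulting running time optimal under the clique hypothesis and the hyperclique hypothesis. The latter asserts that time $n^{k-o(1)}$ is necessary for all $k>h\ge3$~\cite{LVW18}.

The hyperclique hypothesis has since been refuted, by Fischer~\cite{Fis26}, by Alman, Li, Pant, Pratt and Williams~\cite{ALPPW26}, and for $h=3$ by Chan, Itakura, Ma and Yu~\cite{CIMY26}. For every $h$ there is now an algorithm with running time $O(n^{(1-\eps_h)k})$. We call $\eps_h$ its \emph{savings}. High arity is still very expensive, however. The savings in~\cite{ALPPW26} are $2^{-\Theta(2^h)}$, and the algorithm in~\cite{Fis26} proceeds by an induction that removes one unit of arity at a time.

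\begin{center}
\textbf{Question 1:} Must the savings for hypercliques decay exponentially with the arity?
\end{center}

This question has consequences beyond the constant in a running time. On $n$ Boolean variables, savings of $2^{-h}$ are worthless once $h$ exceeds $\log n$. Two well-known problems in complexity theory are stuck at exactly this point.

The first concerns \emph{number-on-forehead} communication~\cite{CFL83}, where each of $h$ players sees all of the input except for one part. The known lower bounds for explicit functions decay exponentially with $h$~\cite{BNS92} and become trivial at $h\approx\log n$. The second concerns $\SA$ circuits, which apply a symmetric function to conjunctions of literals. At quasi-polynomial size these circuits contain all of $\mathsf{ACC}^0$~\cite{Yao90,BT94}. Lower bounds against them are derived from number-on-forehead bounds~\cite{HG91}, and they stop at size $n^{\Omega(\log n)}$~\cite{RW93}. Williams' lower bound for $\mathsf{ACC}^0$~\cite{Wil14} passes through $\SA$ circuits but does not apply to that class itself. To our knowledge, it was open whether even $\NEXP$ or $\ENP$ has $\SA$ circuits of quasi-polynomial size; see also~\cite{Che18}.

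\begin{center}
\textbf{Question 2:} Can hyperclique algorithms prove lower bounds beyond the $\log n$ barrier?
\end{center}

\subsection{Our Results}

\paragraph{Question 1: Dependence on the Arity.}
We show that a quasi-polynomial loss suffices.

\begin{theorem}[Hypercliques]\label{thm:hyperclique}
For all fixed $k>h\ge2$, the $k$-hypercliques of an $h$-uniform hypergraph on $n$ vertices can be counted deterministically in time $O(n^{(1-\eps)k})$, where $\eps=h^{-O(\log h)}$.
\end{theorem}

For small $h$, the constants in~\cite{Fis26,CIMY26} are much better than ours. Our algorithm is designed for large arity, and it remains efficient when $h$ grows with the input. This lets us handle clauses of any width.

\begin{theorem}[Max-SAT]\label{thm:maxsat}
Max-SAT with $n$ variables and $m$ clauses can be solved deterministically in time $2^{(1-\eps)n}\poly(n,m)$, where $\eps=2^{-O((\log\log m)^2)}$. If all clauses have width at most $h$, one can take $\eps=h^{-O(\log h)}$. In both cases the optimal assignments can also be counted.
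\end{theorem}

For quasi-polynomial $m$ the running time is $2^{n-n^{1-o(1)}}$. Earlier algorithms achieve savings $1/\poly(c)$ for $m=cn$ clauses~\cite{DW06,ACW16}, and time $2^{n-n^{1/O(c)}}$ for $m=n^c$ clauses~\cite{SSTT16}. The recent subexponential algorithms for 3-SAT~\cite{OpenAI26,Anthropic26} are not known to help with so many clauses, as discussed in~\cite{ALPPW26}.

\paragraph{Question 2: Lower Bounds.}
Savings of this size are enough for Williams' method of deriving lower bounds from algorithms~\cite{Wil13,Wil14}. We answer Question 2 positively for both models.

\begin{theorem}[Lower bound for $\NEXP$]\label{thm:nexp}
Some language in $\NEXP$ has no $\SA$ circuits of quasi-polynomial size.
\end{theorem}

\begin{theorem}[Lower bounds for $\ENP$]\label{thm:enp}
There are a constant $c$ and functions $\Phi_N\colon\{0,1\}^N\to\{0,1\}$, computable in $\ENP$, such that the following hold for infinitely many $N$.
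\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item Every $\SA$ circuit for $\Phi_N$ has size greater than $2^{2^{\sqrt{\log N}/c}}$.
\item For every $h$ with $2\le h\le 2^{\sqrt{\log N}/c}$ and every balanced partition of the input among $h$ players, every deterministic number-on-forehead protocol for $\Phi_N$ has cost at least $N/h^{c\log h}$.
\end{enumerate}
\end{theorem}

The bound in (ii) is $N^{1-o(1)}$ whenever $h=2^{o(\sqrt{\log N})}$. The step from algorithms to lower bounds is not new. Chen~\cite{Che18} pointed out that a sufficiently fast Max-SAT algorithm would give Theorem~\ref{thm:nexp}. The proof of (ii) follows the pattern of the constructions of rigid matrices with an $\mathsf{NP}$ oracle~\cite{AC19,BHPT20}. Our contribution is the algorithm that these arguments require.

\paragraph{Bonus Question: Back to Max $k$-Cover.}
Let $u$ be the size of the universe, and suppose that every element lies in at most $f$ sets.

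\begin{theorem}[Max $k$-Cover]\label{thm:cover}
Let $h\ge2$ be an integer with $(n/f)^h\ge nu$. Then Max $k$-Cover can be solved in time $g(k)\cdot n^{(1-\eps)k}\poly(n,u)$ for a computable function $g$, where $\eps=h^{-O(\log h)}$.
\end{theorem}

For example, Partial $k$-Dominating Set asks for $k$ vertices that dominate as many vertices as possible. In graphs of maximum degree $n^{1-\delta}$, Theorem~\ref{thm:cover} applies with $h=O(1/\delta)$. The savings are then quasi-polynomial in $\delta$.

\paragraph{Beyond our Main Questions.}
Our savings still tend to zero as $h$ grows. Savings of $1/\poly(h)$ would raise the size bound in Theorem~\ref{thm:enp} to $2^{N^{\Omega(1)}}$, with the same proof. We do not know how to obtain them. Our method also gives no lower bound for functions in $\mathsf P$.

\subsection{Detailed Results and Technical Overview}

All of the above follows from one theorem. A \emph{hole} of a function is a set of variables on which it does not depend.

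\begin{theorem}[Summing a product of functions with holes]\label{thm:main}
There is a function $\lambda(h)=h^{O(\log h)}$ with the following property. Let $h\ge2$, and let $F_1,\dots,F_h\colon\{0,1\}^N\to\mathbb Z$ be functions that each have a hole of size $a$. Suppose that they are given as tables of $2^{N-a}$ integers of $\beta$ bits. Then
\[
\sum_{x\in\{0,1\}^N}F_1(x)\cdots F_h(x)
\]
can be computed deterministically in time $2^{N-a/\lambda(h)}\poly(N,h,\beta)$.
\end{theorem}

If all factors had a common hole, the sum would be easy. We therefore try to merge the factors two at a time, while keeping a hole for each product.

\paragraph{Class sums.}
We partition $\{0,1\}^N$ into classes of size $2^q$, and replace each factor by its sum over each class. Multiplying these class sums takes only about $2^{N-q}$ steps. The result contains unwanted terms, in which different factors are evaluated at different points of a class. A telescoping identity collects them into $h-1$ corrections. In the $j$-th correction, $F_j$ is summed over all \emph{other} points of the class, while $F_{j+1}$ is unchanged. We choose the classes so that moving to another point pushes most of a block from the hole of $F_{j+1}$ into the hole of $F_j$. The two factors then almost share a hole.

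\paragraph{Low-degree holes.}
The word ``almost'' is the first difficulty, because different points of a class expose different small parts of the block. One could split the correction into terms that have true common holes. Keeping most of the block in this way multiplies the number of terms by $2^{\Omega(q)}$. The next step must then use a larger $q$, and over $h$ steps this loses an exponential factor.

We do not split the correction. It is a sum of functions that each read a small part of the block, so it has \emph{low degree} on the block. Low degree serves all the purposes of a hole. It gives a small table, by interpolation from a Hamming ball. It is passed on by later class sums. It is also preserved by products, where degrees merely add. Hence the same $q$ works throughout, and the number of corrections does not depend on $q$.

\paragraph{Merging by rank.}
The second difficulty is that each step uses up some blocks, and the new shared block is narrower than the block spent on it. We must follow every correction, so we cannot choose which two factors are merged. In some branches, a single product absorbs the other factors one by one, and it must not lose a constant fraction of its hole each time.

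We therefore assign ranks as in a union-find structure. Merging two products of equal rank raises the rank and costs a factor $\poly(h)$ in the size of the hole. A product of lower rank has enough wide blocks to be absorbed, one block per step, at almost no cost to the product of higher rank. Ranks never exceed $\log h$, so the total loss is $h^{O(\log h)}$.

\paragraph{Origins of the ideas.}
Multiplying sums and then removing the unwanted terms goes back to Pan's trilinear aggregation~\cite{Pan78}; see also~\cite{SD21}. The hyperclique algorithms~\cite{Fis26,ALPPW26,CIMY26} and Hrube\v{s}'s sum-of-squares identities~\cite{Hru24} exploit that such terms can be cheap for a different reason than the main term. We build on this principle. Our classes resemble the code-based induced matchings of Alon, Moitra and Sudakov~\cite{AMS12}. Interpolation from a Hamming ball is a standard tool for solving polynomial systems~\cite{BKW19,Din21}. What we add is the use of low degree as the invariant of the recursion, together with the merging schedule.

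\section{Preliminaries}\label{sec:prelims}

Logarithms are to base two, and $[m]=\{1,\dots,m\}$. Algorithms run on a random access machine, and $\poly(\cdot)$ denotes a polynomial of absolute constant degree. Every function $F\colon\{0,1\}^N\to\mathbb Z$ is computed by a unique multilinear polynomial. The \emph{monomials of $F$} are those with a nonzero coefficient in it.

A $\SA$ circuit of \emph{size} $s$ consists of $s$ conjunctions of literals, of any width, and an arbitrary Boolean function of the number of satisfied conjunctions. A partition of $N$ input bits among $h$ players is \emph{balanced} if every part has at least $\lfloor N/h\rfloor$ bits. A deterministic \emph{number-on-forehead protocol} of cost $C$ is a binary tree of depth at most $C$ whose leaves are labeled with outputs. Each inner node belongs to one player, and it branches on an arbitrary function of the bits outside that player's part. We write $\ENP$ for time $2^{O(n)}$ with an $\mathsf{NP}$ oracle.

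The following three known results are used only in Section~\ref{sec:lower}. A map $p\colon\{0,1\}^N\to\{0,1\}^N$ is a \emph{projection} if each output bit is an input bit, a negated input bit, or a constant.

\begin{theorem}[Ben-Sasson and Viola~\cite{BV14}]\label{thm:pcp}
For every $L\in\NTIME[2^n]$ there are a constant $c_L\ge1$ and a polynomial-time algorithm with the following behavior. On an input of length $n$, it sets $N=n+\lceil c_L\log n\rceil$ and outputs a list of conditions of the form
\[
\pi(p_1(z))=b_1\ \lor\ \pi(p_2(z))=b_2\ \lor\ \pi(p_3(z))=b_3,
\]
where the $p_i$ are projections and $b_i\in\{0,1\}$. The input is in $L$ if and only if some $\pi\colon\{0,1\}^N\to\{0,1\}$ satisfies every condition for every $z\in\{0,1\}^N$.
\end{theorem}

This is their PCP with projection queries and a 3-CNF decision predicate, padded to the stated value of $N$. We call such a $\pi$ a \emph{valid proof}.

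\begin{theorem}[Easy witnesses~\cite{IKW02,Wil14,MW18}]\label{thm:easy}
Suppose that every language in $\NEXP$ has Boolean circuits of quasi-polynomial size. Then for every exponential-time verifier of a language in $\NEXP$, every input in the language has an accepted witness that is the truth table of a circuit of quasi-polynomial size.
\end{theorem}

\begin{theorem}[Time hierarchy~\cite{Zak83}]\label{thm:hierarchy}
There is a unary language in $\NTIME[2^n]\setminus\NTIME[2^n/n]$.
\end{theorem}

Nondeterministic random access machines and Turing machines simulate each other with polylogarithmic overhead~\cite{GS89}. To contradict Theorem~\ref{thm:hierarchy}, it is therefore enough to reach time $2^n/n^{\omega(1)}$ in our model.

\section{The Algorithm}\label{sec:algorithm}

In this section we prove Theorem~\ref{thm:main}. We use the following parameters, which depend only on $h$:
\[
R=\lfloor\log h\rfloor,\qquad B=60h,\qquad K=2h^2,\qquad W=2h(BK)^R,\qquad T=hK^R.
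\]
Here $R$ will bound the ranks and $T$ the depth of the recursion. Let
\[
\lambda(h)=10h^2(W+1)(2T\log h+1),\qquad q=\Bigl\lfloor\frac{a}{10h^2(W+1)}\Bigr\rfloor,\qquad D=10hq .
\]
Clearly $\lambda(h)=h^{O(\log h)}$. If $q<2T\log h$, then $a<\lambda(h)$, and exhaustive search meets the claimed bound. So assume from now on that
\begin{equation}\label{eq:q}
q\ge 2T\log h .
\end{equation}

Choose pairwise disjoint subsets of the $h$ holes, each of size $\lfloor a/h\rfloor\ge(W+1)D$. This can be done greedily. From each subset take $W$ disjoint \emph{columns}, where a column is a list of $D$ variables. The $\ell$-th variables of all columns form the $\ell$-th \emph{layer}. Also set aside $q$ variables that lie in no column. We write $x=(w,y)$, where $w\in\{0,1\}^q$ consists of these variables.

\subsection{Low-Degree Holes}

A \emph{block} is a set of columns, and its \emph{width} is the number of its columns. A monomial \emph{touches} a block $S$ in layer $\ell$ if it contains the $\ell$-th variable of some column of $S$. Let $\deg_S(F)$ be the largest number of layers in which a single monomial of $F$ touches $S$, with $\deg_S(0)=0$. For a single column, this is the usual degree in its $D$ variables. We have
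\[
\deg_S(F\pm G)\le\max\{\deg_S(F),\deg_S(G)\},\qquad \deg_S(FG)\le\deg_S(F)+\deg_S(G),
\]
and $\deg_{S'}(F)\le\deg_S(F)$ for $S'\subseteq S$. Since $w$ lies in no column, we also have
\begin{equation}\label{eq:fixw}
\deg_S(F)=\max_{w}\,\deg_S\bigl(F(w,\cdot)\bigr).
\end{equation}

For a column $C$, let $X_C$ be the set of points of $\{0,1\}^N$ that have at most $D/10$ ones in $C$. The binary entropy of $1/10$ is less than $1/2$, so $|X_C|\le2^{N-D/2}$. The \emph{sketch} of $F$ at $C$ is the table of its values on $X_C$.

\begin{lemma}[Interpolation]\label{lem:interpolate}
Let $\deg_{\{C\}}(F)\le D/10$, and fix all variables outside $C$. The $2^D$ corresponding values of $F$ can be computed from the sketch at $C$ with $O(D2^D)$ additions and subtractions.
\end{lemma}

\begin{proof}
The restricted function is a multilinear polynomial $P$ of degree at most $D/10$. The coefficient of the monomial with support $I$ is $\sum_{J\subseteq I}(-1)^{|I\setminus J|}P(\mathbf 1_J)$. For $|I|\le D/10$, this uses only values in the sketch. So fill in the unknown values with zeros, apply the fast M\"obius transform, and erase all coefficients with $|I|>D/10$. This gives the coefficients of $P$. The fast zeta transform gives its values.
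\end{proof}

\subsection{Class Sums}

\begin{lemma}\label{lem:code}
There is a map $\kappa\colon\{0,1\}^q\to\mathbb Z_B^D$ such that, for $w\ne w'$, the words $\kappa(w)$ and $\kappa(w')$ agree in at most $q$ positions. It can be constructed in time $2^{N-q}\poly(N)$.
\end{lemma}

\begin{proof}
The number of words that agree with a given word in at least $q$ positions is at most
\[
\binom Dq B^{D-q}\le\Bigl(\frac{10eh}{B}\Bigr)^qB^D\le2^{-q}B^D .
\]
Hence we can pick $2^q$ words greedily, in time $2^qB^D\poly(N)$. This is within the bound, since $N\ge WD\ge D\log B+2q$.
\end{proof}

A \emph{gadget} is a pair $(U,V)$ of disjoint blocks, of widths $b$ and $(B-1)b$ for some $b$. We view it as $B$ \emph{slots} indexed by $\mathbb Z_B$, each an ordered list of $b$ columns. Slot $0$ is $U$, and the other slots partition $V$.

Fix a collection of pairwise disjoint gadgets. For $\Delta\in\mathbb Z_B^D$, let $\sigma_\Delta$ be the following permutation of the coordinates of $y$. In every gadget and every layer $\ell$, it moves the contents of slot $i$ to slot $i+\Delta_\ell$. It fixes all other coordinates. We have $\sigma_\Delta\sigma_{\Delta'}=\sigma_{\Delta+\Delta'}$. Therefore the sets
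\[
\bigl\{(w',\sigma_{\kappa(w')-\kappa(w)}\,y) : w'\in\{0,1\}^q\bigr\}
\]
partition $\{0,1\}^N$ into \emph{classes}. Each class has exactly one point for every value of the first component. Define the \emph{class sum} of $F$ by
\[
(AF)(w,y)=\sum_{w'\in\{0,1\}^q}F\bigl(w',\sigma_{\kappa(w')-\kappa(w)}\,y\bigr).
\]
The function $AF$ is constant on each class.

\begin{lemma}[Telescoping]\label{lem:telescope}
For all $m\ge1$ and all functions $F_1,\dots,F_m$,
\[
\sum_x\prod_{i=1}^mF_i(x)=\sum_y\prod_{i=1}^m(AF_i)(0,y)\;-\;\sum_{j=1}^{m-1}\sum_x\Bigl(\prod_{i<j}AF_i\cdot(AF_j-F_j)\cdot\prod_{i>j}F_i\Bigr)(x).
\]
\end{lemma}

\begin{proof}
Let $P_j=\prod_{i<j}AF_i\cdot\prod_{i\ge j}F_i$. The left-hand side is $\sum_xP_1(x)$, and the product in the $j$-th correction is $P_{j+1}-P_j$. It remains to evaluate $\sum_xP_m(x)$. On a class, the first $m-1$ factors of $P_m$ are constant, and the last factor sums to $AF_m$. So $\sum_xP_m(x)$ is the sum of $\prod_iAF_i$ over one point from each class.
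\end{proof}

The next lemma is the reason why the corrections make progress.

\begin{lemma}[Transferring a hole]\label{lem:transfer}
Let $F\colon\{0,1\}^N\to\mathbb Z$.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item If a block $S$ is disjoint from all gadgets, then $\deg_S(AF)$ and $\deg_S(AF-F)$ are at most $\deg_S(F)$.
\item For every gadget $(U,V)$, we have $\deg_U(AF-F)\le\deg_V(F)+q$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:fixw} we may fix $w$. Then $AF$ is the sum over $w'$ of the functions $y\mapsto F(w',\sigma_\Delta y)$, where $\Delta=\kappa(w')-\kappa(w)$. The function $AF-F$ is the same sum restricted to $w'\ne w$. The monomials of each summand arise from those of $F(w',\cdot)$ by renaming variables. Variables in $S$ are not renamed, which proves (i).

For (ii), let $w'\ne w$ and let $M$ be a monomial of $F(w',\cdot)$. The renaming sends slot $i$ of layer $\ell$ to slot $i-\Delta_\ell$ of the same layer. Suppose that the renamed monomial touches $U$ in layer $\ell$. Then $M$ contains a variable from slot $\Delta_\ell$ of that layer. So either $\Delta_\ell=0$, or $M$ touches $V$ in layer $\ell$. The first case occurs in at most $q$ layers by Lemma~\ref{lem:code}. The second occurs in at most $\deg_V(F)$ layers.
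\end{proof}

\subsection{Merging by Rank}

A \emph{state} consists of $m\le h$ \emph{groups}. Group $i$ has a function $F_i$, a \emph{size} $g_i$, a \emph{rank} $r_i$, and a supply of blocks. The size counts the input factors that have been merged into the group. We keep the groups sorted so that $r_1\le\dots\le r_m$. The \emph{value} of the state is $\sum_x\prod_iF_i(x)$.

One block of each group is its \emph{home} block, and we store $F_i$ by its sketch at the first column of this block. Each other block is either \emph{free} or \emph{frozen}. For every $j\in[m-1]$, the state also has a list $\cU_j$ of blocks that groups $j$ and $j+1$ have come to share. Define
\[
\rho_j=\max\{r_j+1,\;r_{j+1}\}\qquad\text{and}\qquad\nu(r,m)=2mK^{R-r}.
\]
Here $\rho_j$ is the rank that groups $j$ and $j+1$ will receive if they are merged. The number $\nu(r,m)$ is the supply of blocks that we want a group of rank $r$ to have. We call $\cU_j$ \emph{full} if $|\cU_j|=\nu(\rho_j,m-1)$.

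In the initial state, each input factor is a group of size $1$ and rank $0$. Its $W$ columns are divided into $\nu(0,h)$ blocks of width $B^R$. One of them is the home block, and the others are free. All lists are empty. We run Algorithm~\ref{alg:sum} on this state.

\begin{algorithm}[ht]
\caption{}\label{alg:sum}
\begin{algorithmic}[1]
\Procedure{Evaluate}{state}
\If{some list $\cU_j$ is full}\label{line:full}
 \State Replace groups $j$ and $j+1$ by one group with function $F_jF_{j+1}$, size $g_j+g_{j+1}$,\label{line:merge}
 \Statex \hspace{3.8em} rank $\rho_j$, and the blocks of $\cU_j$. Make one of these blocks its home block.
 \State Decrease $m$, empty all lists, make all non-home blocks free, and sort by rank.
\EndIf
\For{$j=1,\dots,m-1$}\label{line:choose}
 \State Select a free block of group $j$ and a free block of group $j+1$, not yet selected in this call.
 \State Take $V_j$ of width $(B-1)B^{R-\rho_j}$ from the first, and $U_j$ of width $B^{R-\rho_j}$ from the second.
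\EndFor
\State Let $A$ be the class sum for the gadgets $(U_1,V_1),\dots,(U_{m-1},V_{m-1})$.
\State $Z\gets\sum_y\prod_{i=1}^m(AF_i)(0,y)$\label{line:main}
\For{$j=1,\dots,m-1$}
 \State Copy the state. In the copy, replace $F_i$ by $AF_i$ for all $i<j$, and $F_j$ by $AF_j-F_j$.\label{line:copy}
 \State In the copy, discard the selected blocks of groups $1,\dots,j$.\label{line:discard}
 \State In the copy, freeze the block of group $j+1$ that contains $U_j$, and add $U_j$ to $\cU_j$.\label{line:freeze}
 \State $Z\gets Z-{}$\Call{Evaluate}{copy}\label{line:recurse}
\EndFor
\State \Return $Z$
\EndProcedure
\end{algorithmic}
\end{algorithm}

For $m=1$ there are no gadgets and no recursive calls. We call the $j$-th recursive call in Line~\ref{line:recurse} \emph{branch $j$}. On a path in the recursion tree, a \emph{phase} starts at the root or directly after a merge, and it lasts until the next merge. The number, order, sizes and ranks of the groups do not change during a phase. Each branch extends only one list, so at most one list is full in Line~\ref{line:full}.

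\begin{lemma}[Invariants]\label{lem:invariants}
Every step of Algorithm~\ref{alg:sum} can be carried out, and the following hold in every state.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item We have $\sum_ig_i=h$ and $g_i\ge2^{r_i}$. The blocks of group $i$ have width $B^{R-r_i}$, and the blocks of all groups are pairwise disjoint.
\item Every block $S$ of group $i$ satisfies $\deg_S(F_i)\le(g_i-1)q$.
\item The members of $\cU_j$ have width $B^{R-\rho_j}$ and lie in distinct frozen blocks of group $j+1$. Every $U\in\cU_j$ satisfies $\deg_U(F_j)\le g_jq$.
\item At the start of a phase with $m$ groups, group $i$ has at least $\nu(r_i,m)$ blocks.
\end{enumerate}
\end{lemma}

\begin{proof}
All four statements hold initially. We proceed by induction along a path in the recursion tree.

\emph{The widths fit.} By (a) we have $g_j+g_{j+1}\ge2^{\rho_j}$. Indeed, either $r_j=r_{j+1}=\rho_j-1$, or $r_{j+1}=\rho_j$. Hence $\rho_j\le R$. Since $\rho_j\ge r_j+1$, a block of group $j$ is wide enough for $V_j$. Since $\rho_j\ge r_{j+1}$, a block of group $j+1$ is wide enough for $U_j$.

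\emph{There are enough blocks.} Consider a phase with $m\ge2$ groups. Group $i$ loses blocks only in branches $j\ge i$, at most two each time. For such $j$ we have $\rho_j\ge r_i+1$. So branch $j$ is taken at most $\nu(r_i+1,m-1)$ times before its list is full and the phase ends. If $r_i<R$, the number of blocks that group $i$ loses in the phase is thus at most
\[
2(m-1)\,\nu(r_i+1,m-1)=4(m-1)^2K^{R-r_i-1}\le(2K-2)K^{R-r_i-1}\le2K^{R-r_i}-2 .
\]
If $r_i=R$, there is no branch $j\ge i$, and the last bound holds as well. By (d), throughout the phase group $i$ has at least
\begin{equation}\label{eq:supply}
\nu(r_i,m)-2K^{R-r_i}+2=\nu(r_i,m-1)+2
\end{equation}
blocks. Group $1$ has no frozen blocks, and for $i>1$ group $i$ has exactly $|\cU_{i-1}|$ of them. No list is full when Line~\ref{line:choose} is reached, and $\rho_{i-1}\ge r_i$. So at that point at most $\nu(r_i,m-1)-1$ blocks of group $i$ are frozen. After setting aside the home block, at least two free blocks remain, as required.

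\emph{Branch $j$ preserves the invariants.} Statement (a) is unaffected. The functions $F_i$ with $i>j$ do not change, so all their degree bounds remain true. Now let $i\le j$. The blocks of group $i$ that survive Line~\ref{line:discard} are disjoint from all gadgets. So are the old members of $\cU_i$, because they lie in frozen blocks. By Lemma~\ref{lem:transfer}(i), the bounds in (b) and (c) on all these blocks still hold. For the new member $U_j$ of $\cU_j$, Lemma~\ref{lem:transfer}(ii) and (b) give
\[
\deg_{U_j}(AF_j-F_j)\le\deg_{V_j}(F_j)+q\le g_jq .
\]

\emph{A merge preserves the invariants.} We have already seen that $g_j+g_{j+1}\ge2^{\rho_j}$. The blocks of the new group have the right width. They lie in distinct blocks of the old group $j+1$, so all blocks remain disjoint. This proves (a). For $U\in\cU_j$, statements (b) and (c) give
\[
\deg_U(F_jF_{j+1})\le g_jq+(g_{j+1}-1)q=(g_j+g_{j+1}-1)q,
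\]
which proves (b). Statement (c) is vacuous after a merge. Finally, the new group has $\nu(\rho_j,m-1)$ blocks, and every other group has at least $\nu(r_i,m-1)$ blocks by \eqref{eq:supply}. This proves (d).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first bound the recursion tree. Since $\rho_j\ge1$, a phase with $m\ge2$ groups contains at most $(m-1)\nu(1,m-1)\le2h^2K^{R-1}=K^R$ recursive calls along any path. There are $h-1$ such phases. So every path has at most $T$ nodes. Each node has fewer than $h$ children, so by \eqref{eq:q} the tree has at most $h^T\le2^{q/2}$ nodes.

A merge does not change the value of a state. By Lemma~\ref{lem:telescope} and induction from the leaves, every call returns the value of its state. In particular, the output is correct.

Next we show that a single call takes $2^{N-q}\poly(N,h)$ arithmetic operations. By Lemma~\ref{lem:invariants}(b), each function has degree at most $hq=D/10$ in its home column. So Lemma~\ref{lem:interpolate} applies to its sketch. Home blocks are never part of a gadget, so the same is true for $AF_i$ and $AF_i-F_i$, by Lemma~\ref{lem:transfer}(i). Note also that $D/2\ge2q$.
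\begin{itemize}[itemsep=2pt]
\item \emph{Class sums.} All points of a class agree on the home column $C$ of group $i$, so $X_C$ is a union of classes. We can thus compute the sketch of $AF_i$ directly from that of $F_i$, with at most $2^{N-D/2+q}\le2^{N-q}$ additions. This also covers Line~\ref{line:copy}.
\item \emph{Line~\ref{line:main}.} For each $i$, we obtain all $2^{N-q}$ values $(AF_i)(0,y)$ by applying Lemma~\ref{lem:interpolate} to every assignment outside the home column that has $w=0$. Then we multiply and add.
\item \emph{Line~\ref{line:merge}.} Let $C'$ be the new home column. It lies in a formerly frozen block, so it differs from the home columns of groups $j$ and $j+1$. Membership in $X_{C'}$ therefore does not depend on either of these two columns. By Lemma~\ref{lem:interpolate}, we can compute $F_j$ and $F_{j+1}$ on $X_{C'}$ with $O(D|X_{C'}|)$ operations. Their pointwise product is the new sketch.
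\end{itemize}
The initial sketches are read off from the input tables.

A branch multiplies the largest absolute value of a function by at most $2^q$. So the function of a group of size $g$ has absolute value at most $2^{g(\beta+Tq)}$. Since $T\le q\le N$, all numbers in the computation have $\poly(N,h,\beta)$ bits.

The total time is $2^{q/2}\cdot2^{N-q}\poly(N,h,\beta)$. Finally, $q/2\ge a/(40h^2(W+1))\ge a/\lambda(h)$.
\end{proof}

\section{Hypercliques, Max-SAT and Max $k$-Cover}\label{sec:applications}

For $h\ge2$, let
\[
\eps_h=\frac1{2(h+1)\lambda(h+1)}=h^{-O(\log h)} .
\]
The next lemma is the usual split-and-list reduction~\cite{Wil05,LVW18}. A \emph{test} is a function with values in $\{0,1\}$, and a \emph{score} is a function with values in $\{0,\dots,M\}$.

\begin{lemma}\label{lem:histogram}
Consider $k>h$ variables over $\{0,1\}^b$, together with $s$ tests and scores that each depend on at most $h$ variables and can be evaluated in time $\tau$. In time $2^{(1-\eps_h)kb}\,\tau\poly(kb,s,M)$ we can compute, for every $t$, the number of assignments that pass all tests and have total score $t$.
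\end{lemma}

\begin{proof}
Partition the variables into $h+1$ parts, each with at least $\lfloor k/(h+1)\rfloor\ge k/(2(h+1))$ variables. Assign every test and every score to a part that it does not read. Let $Y=2^{kb+1}$. Define $F_i$ as the product of the tests assigned to part $i$, multiplied by $Y$ raised to the sum of the scores assigned to part $i$.

Each $F_i$ has a hole of at least $kb/(2(h+1))$ bits, so its table can be computed within the claimed time. Apply Theorem~\ref{thm:main} to $F_1,\dots,F_{h+1}$. The desired numbers are the digits of the result in base $Y$.
\end{proof}

For $k\le h$, exhaustive search examines $2^{kb}\le2^{(1-\eps_h)kb+b}$ assignments, since $\eps_h\le1/h$. So the lemma extends to this case with an extra factor $2^b$.

\begin{proof}[Proof of Theorem~\ref{thm:hyperclique}]
Use $k$ variables with $b=\lceil\log n\rceil$. For every $h$ of the variables, test whether they encode the $h$ distinct vertices of an edge. Exactly $k!$ assignments per hyperclique pass all tests. The time is $n^{(1-\eps_h)k}(\log n)^{O(1)}=O(n^{(1-\eps_h/2)k})$.
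\end{proof}

To remove the bound on the width, we use Schuler's branching rule~\cite{Sch05}. A related reduction for symmetric gates appears in~\cite{SSTT16}.

\begin{lemma}\label{lem:wide}
Consider $s\ge4$ conjunctions of literals over $n$ Boolean variables, with weights in $\{0,\dots,M\}$. In time $2^{(1-\eps)n}\poly(n,s,M)$, where $\eps=2^{-O((\log\log s)^2)}$, we can compute for every $t$ the number of assignments whose satisfied conjunctions have total weight $t$.
\end{lemma}

\begin{proof}
Let $h=2\lceil\log(s+1)\rceil+2$ and $\eps=\eps_h$. While some conjunction contains literals of more than $h$ unassigned variables, choose $h$ of its literals on distinct variables and branch as follows. In the first branch, set all $h$ literals to true and simplify. In the second branch, add the test that they are not all true, and delete the conjunction. The two branches partition the assignments.

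Every path uses the second branch at most $s$ times. So at most $\binom{s+i}{i}\le(s+1)^i$ leaves are reached by using the first branch exactly $i$ times. Such a leaf has $n-ih$ variables, and all its tests and conjunctions have width at most $h$. We solve it by Lemma~\ref{lem:histogram} with $b=1$. Since $\eps\le1/2$, we have $(s+1)2^{-(1-\eps)h}\le1/2$. Up to polynomial factors, the total time is therefore
\[
\sum_{i\ge0}(s+1)^i\,2^{(1-\eps)(n-ih)}\le2\cdot2^{(1-\eps)n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:maxsat}]
The negation of a clause is a conjunction. So Lemma~\ref{lem:wide} with unit weights counts the assignments according to the number of clauses they violate. For clauses of width at most $h$, apply Lemma~\ref{lem:histogram} directly.
\end{proof}

For Max $k$-Cover, we enumerate the sets that overlap too much, as in~\cite{FKR26}. Now we only need to do so from arity $h$ on.

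\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Call an $h$-tuple of sets \emph{overlapping} if its members have a common element. There are at most $uf^h\le n^{h-1}$ overlapping tuples, and we can list them element by element. From an optimal $k$-tuple of sets, remove overlapping $h$-tuples for as long as possible. If $i$ tuples are removed, then $k'=k-ih$ sets remain, and no $h$ of them have a common element.

The algorithm tries every $i\le k/h$ and every sequence of $i$ overlapping tuples. It deletes the elements that these tuples cover, and then chooses the remaining sets $S_{x_1},\dots,S_{x_{k'}}$ as follows. We encode each $x_j$ by $\lceil\log n\rceil$ bits, where unused codes denote the empty set. For every $h$ of the variables, we test that their sets have no common element. If all tests pass, then
\[
\bigl|S_{x_1}\cup\dots\cup S_{x_{k'}}\bigr|=\sum_{I\subseteq[k'],\ 1\le|I|<h}(-1)^{|I|+1}\Bigl|\bigcap_{j\in I}S_{x_j}\Bigr| .
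\]
Adding $u$ to each summand turns it into a score of arity less than $h$. By Lemma~\ref{lem:histogram} and the remark after it, we find the best choice in time $g(k)\,n^{(1-\eps_h)k'}\poly(n,u)$.

Every value found is the coverage of at most $k$ sets, and the optimum is among these values. Since $\eps_h\le1/h$, we have $n^{(h-1)i}\cdot n^{(1-\eps_h)(k-ih)}\le n^{(1-\eps_h)k}$ for every $i$. This gives the claimed time.
\end{proof}

\section{Lower Bounds for Circuits and Protocols}\label{sec:lower}

Fix the unary language $L$ from Theorem~\ref{thm:hierarchy}. Apply Theorem~\ref{thm:pcp} to the input $1^n$, and let $N=n+\lceil c_L\log n\rceil$. We first show that a proof with a small circuit or a cheap protocol can be checked in much less than $2^N$ time.

\begin{lemma}\label{lem:check}
There is a constant $c_0\ge1$ such that the validity of $\pi\colon\{0,1\}^N\to\{0,1\}$ can be decided deterministically
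\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item in time $2^{N-N/2^{c_0(\log\log s)^2}}\,s^{O(1)}N^{O(1)}$, if $\pi$ is given by a $\SA$ circuit of size $s\ge4$;
\item in time $2^{3C+N-N/h^{c_0\log h}}N^{O(1)}$, if $\pi$ is given by a protocol of cost $C$ for $h$ players, $2\le h\le N$, with a balanced partition.
\end{enumerate}
The protocol in (ii) has a description whose length obeys the same bound.
\end{lemma}

\begin{proof}
There are polynomially many conditions. For each of them, we count the $z$ that violate it. These are the $z$ with $\pi(p_i(z))\ne b_i$ for all $i\in\{1,2,3\}$. The proof is valid if and only if all counts are zero.

(i) A conjunction of literals composed with a projection is a conjunction of literals or a constant. So each function $z\mapsto\pi(p_i(z))$ is again a symmetric function of $s$ conjunctions. Give the conjunctions of the $i$-th function the weight $(s+1)^{i-1}$. The total satisfied weight then determines how many conjunctions of each of the three functions are satisfied. Hence it determines whether $z$ is violating. Apply Lemma~\ref{lem:wide} to these $3s$ conjunctions.

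(ii) We describe the protocol by its tree, with a table of at most $2^{N-\lfloor N/h\rfloor}$ bits at each inner node. The indicator of reaching a given leaf is a product of $h$ functions, one for each player. Each of them reads at most $N-\lfloor N/h\rfloor$ bits. This remains true after composing with a projection, since each output bit of a projection depends on at most one input bit.

The number of violating $z$ is a sum over the at most $2^{3C}$ triples of leaves whose outputs are $1-b_1$, $1-b_2$ and $1-b_3$. Each triple contributes the sum over $z$ of a product of $3h$ functions. Each of these has a hole of size $\lfloor N/h\rfloor\ge N/(2h)$. Apply Theorem~\ref{thm:main}, and choose $c_0$ so that $2h\lambda(3h)\le h^{c_0\log h}$ for all $h\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:enp}]
The map $n\mapsto N$ is strictly increasing. If $N$ corresponds to some $n$ with $1^n\in L$, let $\Phi_N$ be the valid proof with the lexicographically first truth table. Otherwise let $\Phi_N=0$. The truth table of $\Phi_N$ can be found by prefix search with an $\mathsf{NP}$ oracle in time $2^{O(N)}$. So the family is in $\ENP$.

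Let $c=c_0+3$, and suppose that for every large $N$ at least one of (i) and (ii) fails. We decide $L$ nondeterministically as follows. On input $1^n$, guess one of two objects:
\begin{itemize}[itemsep=0pt]
\item a $\SA$ circuit of size at most $s=2^{2^{\sqrt{\log N}/c}}$; or
\item a number $h$ with $2\le h\le2^{\sqrt{\log N}/c}$, a balanced partition, and a protocol of cost $C<N/h^{c\log h}$.
\end{itemize}
Accept if the guessed object computes a valid proof. If $1^n\in L$, we can guess an object that computes $\Phi_N$. If $1^n\notin L$, no valid proof exists. So the algorithm is correct for all large $n$.

We check validity using Lemma~\ref{lem:check}. For a circuit, we have $2^{c_0(\log\log s)^2}=N^{c_0/c^2}\le\sqrt N$ and $s=2^{N^{o(1)}}$. For a protocol, we have $h^{c_0\log h}\le N^{c_0/c^2}\le\sqrt N$. Since $h^{3\log h}\ge8$, we also have $3C\le\frac38N/h^{c_0\log h}$. In both cases, guessing and checking take time $2^{N-\Omega(\sqrt N)}=2^n/n^{\omega(1)}$. This contradicts Theorem~\ref{thm:hierarchy}.
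\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nexp}]
Suppose that every language in $\NEXP$ has $\SA$ circuits of quasi-polynomial size. Then it also has ordinary Boolean circuits of quasi-polynomial size. Consider the verifier for $L$ that reads the truth table of $\pi$ and checks its validity by exhaustive search. By Theorem~\ref{thm:easy}, every $1^n\in L$ has a valid proof $\pi$ that is computed by a Boolean circuit of quasi-polynomial size.

Circuit evaluation is in $\mathsf P$, so by our assumption it has $\SA$ circuits of quasi-polynomial size. Hard-wire the description of the circuit for $\pi$ into such a circuit. Quasi-polynomials are closed under composition. So $\pi$ has a $\SA$ circuit of size $s=2^{(\log n)^d}$, for a constant $d$ independent of $n$.

We can now decide $L$ by guessing a circuit of this size and applying Lemma~\ref{lem:check}(i). Since $2^{c_0(\log\log s)^2}=2^{O((\log\log n)^2)}=n^{o(1)}$, this takes nondeterministic time $2^{n-n^{1-o(1)}}$. This contradicts Theorem~\ref{thm:hierarchy}.
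\end{proof}

\end{document}
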